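\documentclass[leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,bm,times,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\op}{\operatorname}
\newcommand{\Spec}{\op{Spec}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\Sing}{\op{Sing}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\aone}{{\mathbb A}^1}
\newcommand{\gm}{{\mathbb G}_{\op{m}}}
\newcommand{\Nis}{\mathrm{Nis}}
\newcommand{\lse}{\mathrm{lse}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\EM}{\mathrm{K}}
\newcommand{\K}{{\mathbf K}}
\newcommand{\M}{{\mathbf M}}
\newcommand{\bpi}{\bm{\pi}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cY}{\mathscr{Y}}

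\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{remintro}[thmintro]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{{\bf Torsors over arbitrary commutative rings \\ and $\aone$-homotopy theory}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an affine representability theorem for torsors that is valid over every commutative ring. For a split reductive group $G$, Nisnevich locally trivial $G$-torsors are classified up to isomorphism by the sheafified left Kan extension of the motivic classifying space of $G$. The ring may be singular, non-reduced or of mixed characteristic. Consequently, connectivity estimates in $\aone$-homotopy theory give classification theorems over all Noetherian algebras, with the same dimension bounds as for smooth varieties. We apply this to octonion algebras in dimension $\leq 3$, and to torsors under spin groups and exceptional groups. For example, over a Noetherian ring of dimension $\leq 7$ that contains a field, locally trivial $\op{E}_8$-torsors are classified by their second Chern class.
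\end{abstract}

\begin{footnotesize}
\tableofcontents
\end{footnotesize}

\section{Introduction}
Asok, Hoyois and Wendt \cite{AHW} classify generically split octonion algebras over smooth affine varieties of small dimension in two steps. First, a representability theorem \cite{AHW1,AHW2} identifies $\op{G}_2$-torsors with $\aone$-homotopy classes of maps to a classifying space. Second, they compute the first few homotopy sheaves of that space. Octonion algebras make sense over any commutative ring, but this method is confined to smooth algebras, a restriction that \cite[Remark 3]{AHW} describes as seemingly unavoidable. The purpose of this paper is to remove it, for $\op{G}_2$ and for all split reductive groups at once.

The obstacle is that torsors over singular rings are not $\aone$-invariant; this fails already for line bundles on a cuspidal curve. No $\aone$-invariant theory can classify them. We show that the motivic classifying space still determines them, provided one extends it from smooth algebras to all algebras \emph{without} imposing homotopy invariance a second time.

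\subsubsection*{Representability over arbitrary rings}
Fix a base ring $k$. Given a space-valued functor $\cX$ on smooth $k$-algebras, let $\cX^{\lse}$ be the Nisnevich sheafification of
\[
R\longmapsto \colim_{P\to R,\ P\text{ smooth}}\cX(P).
\]
We call it the \emph{lisse extension} of $\cX$, after the lisse motivic cohomology of Elmanto--Morrow \cite{EM} and Bouis \cite{Bouis}. Write $\cB_G$ for the motivic localization of the classifying space $\B_{\Nis}G$.

\begin{thmintro}[See Theorem~\ref{thm:rep}]
\label{thmintro:rep}
Let $k$ be a field or a Dedekind ring, and let $G$ be a totally isotropic reductive $k$-group scheme. For every commutative $k$-algebra $R$, the natural map
\[
\HH^1_{\Nis}(R,G)\longrightarrow\pi_0\,\cB_G^{\lse}(R)
\]
is a bijection. In particular, taking $k=\Z$, this holds for all split reductive groups and all commutative rings.
\end{thmintro}

The source of this map is the set of isomorphism classes of $G$-torsors that are trivial over every residue field of $R$. When $R$ is smooth, the target is $[\Spec R,\B_{\Nis}G]_{\aone}$, and the statement is the representability theorem of Morel, Schlichting and Asok--Hoyois--Wendt \cite{Morel,Schlichting,AHW1,AHW2,AHW3}. Lisse extension preserves connectivity and fiber sequences with connected base, so Theorem~\ref{thmintro:rep} makes the obstruction theory of the smooth case available in general.

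\begin{thmintro}[See Theorem~\ref{thm:transfer}]
\label{thmintro:transfer}
With $k$ and $G$ as above, let $\cB_G\to\cY$ be a pointed map to a connected motivic space, with $n$-connected fiber. If $R$ is a Noetherian $k$-algebra, then
\[
\HH^1_{\Nis}(R,G)\longrightarrow\pi_0\,\cY^{\lse}(R)
\]
is bijective when $\dim R\leq n$ and surjective when $\dim R\leq n+1$.
\end{thmintro}

\begin{remintro}
The closest earlier results for singular rings concern projective modules. Schlichting \cite{Schlichting} uses a sheafified plus construction and homology stability to define an Euler class, which detects free summands in rank $\dim R$ over Noetherian rings with infinite residue fields. Fasel and Yakerson \cite{FY} classify vector bundles of rank equal to the dimension on normal affine surfaces and threefolds over algebraically closed fields by motivic Chern classes. The stable prototype of Theorem~\ref{thmintro:rep} is the observation of Bhatt and Lurie that connective K-theory is left Kan extended from smooth algebras \cite[Appendix A]{EHKSY}. For general $G$ the Kan extension alone misses some torsors (Example~\ref{ex:azumaya}), and the work lies in controlling its sheafification.
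\end{remintro}

\subsubsection*{Octonion algebras over singular rings}
Let $k$ be a field, and write $\Z(2)^{\lse}$ for the lisse extension of the weight $2$ motivic complex. On local rings it is the truncation in degrees $\leq 2$ of the motivic complex of \cite{EM}. The group $\HH^4_{\Nis}(X,\Z(2)^{\lse})$ is $\op{CH}^2(X)$ for smooth $X$, and it receives a second Chern class in general. The next result extends \cite[Theorem 1]{AHW} and the first case of \cite[Theorem 5]{AHW}.

\begin{thmintro}[See Theorem~\ref{thm:g2}]
\label{thmintro:g2}
Let $k$ be an infinite perfect field of characteristic unequal to $2$, and let $X=\Spec R$ for a Noetherian $k$-algebra $R$ of dimension $\leq 3$. Consider the octonion $R$-algebras that split over every residue field.
\begin{enumerate}[noitemsep,topsep=1pt]
\item Each of them is a Zorn algebra.
\item The map $c_2:\HH^1_{\Nis}(X,\op{G}_2)\to\HH^4_{\Nis}(X,\Z(2)^{\lse})$ is surjective, and its fibers are the orbits of an action of $\HH^3_{\Nis}(X,\K^{\op{M}}_4/3)$.
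\item If $k$ is algebraically closed and $R$ is reduced and of finite type, then $c_2$ is bijective.
\end{enumerate}
\end{thmintro}

\subsubsection*{Spin groups and exceptional groups}
For larger groups the mod $3$ invariant disappears, and the range can be much longer. Define $d(G)$ by the table
\[
\begin{array}{c|ccccc}
G&\op{Spin}_n\ (n\geq 7)&\op{F}_4&\op{E}_6&\op{E}_7&\op{E}_8\\ \hline
d(G)&3&3&4&5&7
\end{array}
\]
where all groups are split and simply connected.

\begin{thmintro}[See Theorem~\ref{thm:exceptional}]
\label{thmintro:exceptional}
Let $G$ be one of these groups, let $R$ be a Noetherian ring containing a field, and take $k$ to be the prime field. With $X=\Spec R$, the map
\[
c_2:\HH^1_{\Nis}(X,G)\longrightarrow\HH^4_{\Nis}(X,\Z(2)^{\lse})
\]
is bijective if $\dim R\leq d(G)$ and surjective if $\dim R\leq d(G)+1$.
\end{thmintro}

\begin{remintro}
Theorems~\ref{thmintro:rep} and \ref{thmintro:transfer} hold in mixed characteristic. A field appears in Theorems~\ref{thmintro:g2} and \ref{thmintro:exceptional} because we compute homotopy sheaves only over fields. As in \cite{AHW}, we say nothing about torsors that remain non-trivial over some residue field.
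\end{remintro}

\subsubsection*{Overview of sections}
The difference between $\B_{\Nis}G$ and $\cB_G$ is built from the groups $\ker(G(P[t_1,\ldots,t_n])\to G(P))$. The idea of the proof is that their lisse extensions, even after twisting by a torsor, have no cohomology on affine schemes, much like quasi-coherent sheaves. Section~\ref{sec:kan} proves this in an abstract setting; the key point is Proposition~\ref{prop:polynomial}. Section~\ref{sec:rep} deduces representability, and Section~\ref{sec:classification} contains the classification results.

\subsubsection*{Preliminaries/Notation}
Rings are commutative. We write $\Sm_k$ for the category of smooth $k$-algebras, and view motivic spaces as functors on $\Sm_k$. Limits and colimits of spaces are homotopy limits and colimits. To avoid set-theoretic issues one may bound the size of all algebras by a large cardinal. We set $A[\Delta^n]=A[z_0,\ldots,z_n]/(\sum z_i-1)$ and $\Sing F(A)=|F(A[\Delta^\bullet])|$.

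A \emph{Nisnevich square} $(A\to B,f)$ consists of an \'etale map $A\to B$ and an element $f\in A$ with $A/f\cong B/f$. A functor $F$ is \emph{excisive} if $F(0)\simeq\ast$ and $F(A)\simeq F(A_f)\times_{F(B_f)}F(B)$ for all such squares. Excisive functors are the same as Nisnevich sheaves \cite[\S\S 2--3]{AHW1}. We will often use the following fact \cite[\S 4.2]{AHW1}.
\begin{itemize}
\item[(R)] A sifted colimit of Cartesian squares of spaces is Cartesian, provided that $\pi_0$ of the terminal corner is a constant diagram.
\end{itemize}
A functor \emph{has connected values} if each $F(A)$ is connected. In contrast, \emph{$n$-connected} always refers to the homotopy sheaves $\bpi_i$. All cohomology is Nisnevich cohomology.

\section{Kan extensions and Nisnevich excision}
\label{sec:kan}
We first record the formal properties of lisse extension. We then study excisive functors $\Psi$ with $\Sing\Psi\simeq\ast$. The outcome is that having connected values is a local property of such functors, in the presence of a form of Quillen's dilation principle (Theorem~\ref{thm:patching}).

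\subsection{Lisse extension}
For a functor $F$ on $\Sm_k$, write $LF(R)=\colim_{P\to R}F(P)$ for its left Kan extension to all $k$-algebras. The indexing category has finite coproducts, so it is sifted. Hence $L$ preserves finite products as well as colimits. It sends a smooth affine $k$-scheme to its functor of points, and each $LF$ commutes with filtered colimits of algebras.

The sheafification $F^{\lse}$ of $LF$ depends only on the sheafification of $F$, because restriction to $\Sm_k$ preserves excisive functors. Thus $(-)^{\lse}$ is a left adjoint between categories of sheaves, and it preserves finite products. For a sheaf of abelian groups $\M$ on $\Sm_k$, put $L_0\M=\bpi_0(\M^{\lse})$; this is right exact in $\M$.

\begin{lem}
\label{lem:formal}
\begin{enumerate}[noitemsep,topsep=1pt]
\item If $\cX$ is a pointed $n$-connected sheaf, then $\cX^{\lse}$ is $n$-connected. If $n\geq1$, then $\bpi_{n+1}(\cX^{\lse})=L_0\bpi_{n+1}(\cX)$.
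\item Lisse extension preserves fiber sequences of sheaves $\cF\to\cX\to\cY$ with $\cY$ pointed and $0$-connected.
\end{enumerate}
\end{lem}

\begin{proof}
A functor preserving colimits and finite products preserves group objects, actions and bar constructions. In (2), $\cY=\B\Omega\cY$ and $\cX$ is the quotient of $\cF$ by $\Omega\cY$, which proves the claim. In (1), $\cX=\B^{n+1}\Omega^{n+1}\cX$, so $\cX^{\lse}=\B^{n+1}(\Omega^{n+1}\cX)^{\lse}$. Finally, $\bpi_0(F^{\lse})$ depends only on $\bpi_0(F)$, since the right adjoint preserves sheaves of sets.
\end{proof}

\subsection{Functors determined by polynomial algebras}
Let $A$ be any ring and $\Psi$ a functor on $\Sm_A$. Write $\Psi^{\an}$ for the left Kan extension, to animated (i.e., simplicial) $A$-algebras, of the restriction of $\Psi$ to finitely generated polynomial $A$-algebras. It preserves sifted colimits \cite[\S 5.5.8]{HTT}. In particular, it may be computed from \emph{any} simplicial resolution of an algebra. The next result is an unstable relative of the fact that, for regular rings, the K-groups defined by Gersten and Swan through free resolutions agree with those of Karoubi and Villamayor.

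\begin{prop}
\label{prop:polynomial}
Let $\Psi$ be an excisive functor on $\Sm_A$ with connected values, and assume $\Sing\Psi\simeq\ast$. Then $\Psi^{\an}(S)\to\Psi(S)$ is an equivalence for every smooth $A$-algebra $S$.
\end{prop}

\begin{proof}
Let $\mathscr{S}$ be the class of smooth algebras $S$ such that the conclusion holds for $S[x_1,\ldots,x_m]$ for all $m\geq0$. It contains $A$ and is closed under retracts. We will establish the following claim.
\begin{itemize}
\item[($*$)] If $S\in\mathscr{S}$, and $u\in S$ defines a map $\Spec S\to\aone_A$ that is smooth along $u=0$, then $S/u\in\mathscr{S}$.
\end{itemize}
This suffices. Indeed, every smooth algebra is a retract of one of the form $A[x]/(u_1,\ldots,u_r)$ in which some $r\times r$ Jacobian minor $\delta$ is invertible \cite[Tag 07CH]{Stacks}. We reach such an algebra from $A[x,y]$ by applying ($*$) successively to $y\delta-1,u_1,\ldots,u_r$. The hypotheses of ($*$) persist when we adjoin variables to $S$, so we need only compare $\Psi^{\an}$ and $\Psi$ at $C=S/u$.\newline

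\noindent{\bf Step 1.} Let $V_n$ be the module of $A$-valued functions on $[n]=\{0,\ldots,n\}$, with its standard basis $z_0,\ldots,z_n$. The normalized complex of the simplicial module $V_\bullet$ is an isomorphism $A\to A$ in degrees $1$ and $0$. Therefore $A[z_\bullet]:=\op{Sym}V_\bullet$ is simplicially homotopy equivalent to $A$, through the augmentation $z_i\mapsto0$. The map $u\mapsto\sum z_i$ makes it a simplicial $A[u]$-algebra, polynomial over $A[u]$ in each degree. For an $A[u]$-algebra $S'$, set
\[
Q_n(S')=S'\otimes_{A[u]}A[z_0,\ldots,z_n]=S'[z_0,\ldots,z_n]/(\textstyle\sum z_i-u).
\]
Since $u$ is a non-zero-divisor in $S$, the simplicial algebra $Q_\bullet(S)$ is a resolution of $C$. Its terms are polynomial over $S$, so $\Psi^{\an}(C)\simeq|\Psi(Q_\bullet(S))|$.\newline

\noindent{\bf Step 2.} Put $T(S')=|\Psi(Q_\bullet(S'))|$ for $A[u]$-algebras $S'$ that are smooth over $A$. There is a natural augmentation $T(S')\to\Psi(S'/u)$, and by Step 1 we must show that it is an equivalence for $S'=S$.

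Since $\Psi$ has connected values, (R) shows that $T$ is excisive. If $u$ is a unit in $S'$, rescaling the $z_i$ identifies $Q_\bullet(S')$ with $S'[\Delta^\bullet]$, so $T(S')=\Sing\Psi(S')\simeq\ast$. It follows that $T(S')\to T(S'')$ is an equivalence for every Nisnevich square $(S'\to S'',u)$.\newline

\noindent{\bf Step 3.} As $C$ is smooth over $A$, there is a Nisnevich square $(S\to S',u)$ such that $S'\to C$ has an $A$-algebra section \cite[Tag 07M7]{Stacks}. The resulting map $C[u]\to S'$ is an isomorphism modulo $u$ and is \'etale along $u=0$. After inverting an element of $1+uS'$, it is \'etale. Step 2 now gives $T(S)\simeq T(S')\simeq T(C[u])$, compatibly with the augmentations. Finally, $Q_\bullet(C[u])=C[z_\bullet]$ is simplicially homotopy equivalent to $C$, and any functor preserves simplicial homotopies. Thus $T(C[u])\simeq\Psi(C)$.
\end{proof}

For a pointed functor $\Phi$ and variables $x=(x_1,\ldots,x_m)$, write $\Phi(B[x],x)$ for the fiber of the map $\Phi(B[x])\to\Phi(B)$ given by $x\mapsto0$.

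\begin{defn}
A pointed functor $\Phi$ \emph{admits dilation} if, for all $B$, all $f\in B$ and all $m$, the map
\begin{equation}
\label{eq:dilation}
\colim\bigl(\Phi(B[x],x)\xrightarrow{x\mapsto fx}\Phi(B[x],x)\xrightarrow{x\mapsto fx}\cdots\bigr)\longrightarrow\Phi(B_f[x],x),
\end{equation}
given on the $N$-th term by $x\mapsto f^{-N}x$, is an equivalence.
\end{defn}

\begin{cor}
\label{cor:untwisted}
Let $\Psi$ be a pointed excisive functor on $\Sm_k$ with connected values and $\Sing\Psi\simeq\ast$. Then $L\Psi$ has connected values and is excisive on all $k$-algebras. If $\Psi$ admits dilation, then so does $L\Psi$.
\end{cor}

\begin{proof}
A sifted colimit of connected spaces is connected. By Proposition~\ref{prop:polynomial} and transitivity of Kan extensions, $L\Psi=\Psi^{\an}$.

Let $(A\to B,f)$ be a Nisnevich square. We first lift it to an ind-smooth algebra. Choose a surjection from a polynomial $k$-algebra onto $A$, and let $A_0$ be the henselization along its kernel. Put $I=\ker(A_0\to A)$. Lift $f$ to $f_0\in A_0$ and $B$ to an \'etale $A_0$-algebra $B_0$ \cite[Tag 04D1]{Stacks}. By the henselian property, the map $B_0/f_0\to B/f=A/f$ lifts to $A_0/f_0$. Hence $B_0/f_0=A_0/f_0\times D$ with $D/ID=0$. There is therefore an element of $B_0$ congruent to $(1,0)$ modulo $f_0$ and to $1$ modulo $I$. After inverting it, $(A_0\to B_0,f_0)$ is a Nisnevich square lifting the given one.

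Now choose a resolution $P_\bullet\to A$ by polynomial $A_0$-algebras. Each square $(P_n\to P_n\otimes_{A_0}B_0,f_0)$ is a filtered colimit of Nisnevich squares in $\Sm_k$, so $L\Psi$ sends it to a Cartesian square. By flatness, the four corners resolve $A$, $A_f$, $B$ and $B_f$. Excision follows from (R).

For dilation, choose a resolution $P_\bullet\to B$ by polynomial algebras over the polynomial ring $k[f]$. The map \eqref{eq:dilation} for $L\Psi$ is an equivalence for each $P_n$, by passage to a filtered colimit. By (R), its realization is the map \eqref{eq:dilation} for $B$.
\end{proof}

\subsection{A patching theorem}
We need Corollary~\ref{cor:untwisted} for twisted forms of $L\Psi$ over a singular ring. These are not given as Kan extensions, so a separate argument is required. Its last step is the splitting argument of Quillen \cite{Quillen}. The new point is that Proposition~\ref{prop:polynomial}, applied over a singular base, supplies the polynomial families that this argument needs.

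\begin{thm}
\label{thm:patching}
Let $R$ be a ring, and let $\Phi$ be a pointed excisive functor on $R$-algebras with $\Sing\Phi\simeq\ast$. Suppose there is a Nisnevich cover $R\to R'$ such that the restriction of $\Phi$ to $R'$-algebras has connected values and admits dilation. Then $\Phi$ has connected values.
\end{thm}

\begin{proof}
\noindent{\bf Step 1.} We claim that $\Phi$ admits dilation. Fix $B$ and $f$. Both sides of \eqref{eq:dilation} define excisive functors on \'etale $B$-algebras, since filtered colimits commute with finite limits. They agree on the algebras receiving an $R$-algebra map from $R'$. These form a covering sieve, so the claim follows.\newline

\noindent{\bf Step 2.} Call an $R$-algebra $A$ \emph{good} if $\Phi(A')$ is connected for every $A$-algebra $A'$. We claim that if $(A\to B,f)$ is a Nisnevich square with $A_f$ and $B$ good, then $A$ is good. The hypothesis is stable under any base change $A\to A'$, so it is enough to show that $\Phi(A)$ is connected. Writing $\Gamma=\pi_1\Phi$, excision gives
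\[
\pi_0\Phi(A)=\Gamma(A_f)\backslash\Gamma(B_f)/\Gamma(B).
\]

Let $\gamma\in\Gamma(B_f)$. Since $A_f$ is good, Proposition~\ref{prop:polynomial} applies to the restriction of $\Phi$ to $\Sm_{A_f}$, a category that contains $B_f$. The fundamental group commutes with sifted colimits of pointed connected spaces. Hence there exist
\[
g\in\Gamma(A_f[w_1,\ldots,w_m])\quad\text{and}\quad b\in B_f^m\quad\text{with}\quad g(b)=\gamma.
\]
The element $g(b+x)^{-1}g(b)\in\Gamma(B_f[x])$ is trivial at $x=0$. By Step 1, it equals $\epsilon(f^{-N}x)$ for some $N$ and some $\epsilon\in\Gamma(B[x])$. The maps $A\to B/f^j$ are surjective, so $B_f=A_f+f^NB$. Choose $a\in A_f^m$ and $c\in B^m$ with $b+f^Nc=a$ in $B_f^m$. Substituting $x=f^Nc$, we obtain
\[
\gamma=g(a)\,\epsilon(c)\in\Gamma(A_f)\cdot\Gamma(B).
\]
There is thus only one double coset.\newline

\noindent{\bf Step 3.} Define a functor by sending good algebras to a point and all other algebras to the empty space. By Step 2 it is excisive, hence a Nisnevich sheaf. It takes the value $\ast$ on $R'$-algebras, and therefore also on $R$.
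\end{proof}

\section{Affine representability}
\label{sec:rep}
In this section we apply the preceding results to each simplicial degree of $\Sing\B G$, and then realize. Throughout, $k$ is a ring and $G$ is a smooth affine $k$-group scheme.

\subsection{The Bass--Quillen property}
The only property of $G$ that we use concerns smooth algebras.

\begin{defn}
We say that $G$ has the \emph{Bass--Quillen property} if $\HH^1_{\Nis}(P,G)\to\HH^1_{\Nis}(P[t],G)$ is bijective for every $P\in\Sm_k$.
\end{defn}

Recall that a reductive group is totally isotropic if, Zariski locally, each simple factor of its adjoint group contains $\gm$; split groups are examples. Totally isotropic reductive groups have the Bass--Quillen property if $k$ is a field, by \cite[Theorem 3.3.7]{AHW2} and \cite[Theorem 2.4]{AHW3}, and if $k$ is a Dedekind ring, by \cite[Theorem 1.16]{Liu}. For $\op{GL}_n$ this goes back to Quillen, Suslin, Lindel and Popescu.

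Assume from now on that $G$ has this property. For $P\in\Sm_k$, set
\[
G_n(P)=G(P[\Delta^n]),\qquad N_n(P)=\ker\bigl(G_n(P)\to G(P)\bigr),
\]
where the map is evaluation at the $0$-th vertex. We identify $P[\Delta^n]$ with $P[t]=P[t_1,\ldots,t_n]$ so that this vertex is the origin.

\begin{lem}
\label{lem:congruence}
\begin{enumerate}[noitemsep,topsep=1pt]
\item The sheaf $\cB_G$ is the Nisnevich sheafification of $|\B G_\bullet|$.
\item The functor $\B N_n$ on $\Sm_k$ is excisive, admits dilation, and satisfies $\Sing\B N_n\simeq\ast$.
\end{enumerate}
\end{lem}

\begin{proof}
The functor $\Sing\B_{\Nis}G$ is $\aone$-invariant, and it is excisive by (R) and the Bass--Quillen property. It is therefore $\cB_G$; this is the argument of \cite{AHW1}. Every Nisnevich locally trivial torsor over $P[\Delta^n]$ is extended, so it is trivial locally on $P$. Thus $\B_{\Nis}G(-[\Delta^n])$ is the sheafification of $\B G_n$, which gives (1).

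Consider the fiber of $\B_{\Nis}G(P[t])\to\B_{\Nis}G(P)$ over the trivial torsor. It is excisive in $P$. It is connected by the Bass--Quillen property and the surjectivity of $G(P[t])\to G(P)$, so it equals $\B N_n(P)$. The homomorphism $g(t)\mapsto g(\lambda t)$ is an $\aone$-homotopy from the trivial endomorphism of $N_n$ to the identity, whence $\Sing\B N_n\simeq\ast$. Finally,
\[
\colim\bigl(P[x]\xrightarrow{x\mapsto fx}P[x]\to\cdots\bigr)\cong P\times_{P_f}P_f[x].
\]
As $G$ is affine and finitely presented, the formula defining $N_n$ commutes with this colimit and with this fiber product. Taking kernels at $x=0$ gives dilation.
\end{proof}

\subsection{The representability theorem}
Set $\cH_n=(\B G_n)^{\lse}$. This is a simplicial object in sheaves on $k$-algebras. Since $G$ is smooth and affine, $LG=G$, and so $\cH_0(R)$ is the groupoid of Nisnevich locally trivial $G$-torsors over $R$. Let $v:\cH_n\to\cH_0$ be induced by the $0$-th vertex, and let $s:\cH_0\to\cH_n$ be the degeneracy, so that $vs=\op{id}$.

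\begin{prop}
\label{prop:levelwise}
For every $k$-algebra $R$, the map $v:\cH_n(R)\to\cH_0(R)$ has connected fibers.
\end{prop}

\begin{proof}
Fix a torsor $E\in\cH_0(R)$. For an $R$-algebra $A$, let $\Phi(A)$ be the fiber of $\cH_n(A)\to\cH_0(A)$ over $E_A$, pointed by $s(E_A)$. This functor is excisive. We verify the other hypotheses of Theorem~\ref{thm:patching}.

The formula $g(t)\mapsto g(\lambda t)$ defines a map $\B G_n\times\aone\to\B G_n$ over $\B G$. Lisse extension preserves finite products and $\aone$, so we obtain an $\aone$-homotopy $\cH_n\times\aone\to\cH_n$ over $\cH_0$ from $sv$ to the identity. Its pullback along $E$ contracts $\Phi$. Hence $\Sing\Phi\simeq\ast$.

By Lemma~\ref{lem:formal}, $(\B N_n)^{\lse}\to\cH_n\to\cH_0$ is a fiber sequence. By Lemma~\ref{lem:congruence} and Corollary~\ref{cor:untwisted}, the functor $L\B N_n$ is already a sheaf, has connected values and admits dilation. If $R\to R'$ is a Nisnevich cover trivializing $E$, then $\Phi\simeq L\B N_n$ as pointed functors on $R'$-algebras. Theorem~\ref{thm:patching} shows that $\Phi(R)$ is connected.
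\end{proof}

\begin{thm}
\label{thm:rep}
Let $G$ be a smooth affine group scheme over a ring $k$, with the Bass--Quillen property. For every $k$-algebra $R$, the map $\HH^1_{\Nis}(R,G)\to\pi_0\,\cB_G^{\lse}(R)$ is a bijection. It is natural in $R$ and in $G$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:levelwise}, $v$ is bijective on $\pi_0$, and hence so is $s$. The simplicial set $\pi_0\cH_\bullet(R)$ is therefore constant with value $\HH^1_{\Nis}(R,G)$, for every $R$. This has two consequences. First, $\pi_0|\cH_\bullet(R)|=\HH^1_{\Nis}(R,G)$. Second, by (R), the functor $R\mapsto|\cH_\bullet(R)|$ is excisive, so it is also the colimit of $\cH_\bullet$ in sheaves. Since lisse extension preserves colimits, that colimit is $|\B G_\bullet|^{\lse}$, which is $\cB_G^{\lse}$ by Lemma~\ref{lem:congruence}.
\end{proof}

\begin{rem}
Suppose that $H$ also has the Bass--Quillen property. Given a homomorphism $H\to G$, a class in $\HH^1_{\Nis}(R,G)$ comes from $\HH^1_{\Nis}(R,H)$ if and only if its classifying map lifts to $\cB_H^{\lse}$. Moreover, any morphism $\cB_H\to\cB_G$ in the $\aone$-homotopy category of $k$ defines a natural operation on isomorphism classes of locally trivial torsors over all $k$-algebras.
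\end{rem}

\begin{ex}
\label{ex:azumaya}
One cannot omit the sheafification. An element of $\pi_0L\cB_G(R)$ is pulled back from a Nisnevich locally trivial torsor over a smooth algebra. If $k$ is a field and $G=\op{PGL}_n$, such a torsor has trivial Brauer class, because the Brauer group of a regular domain injects into that of its fraction field. However, there are singular affine surfaces with locally trivial Azumaya algebras of non-zero Brauer class \cite{Ojanguren}. In particular, Theorem~\ref{thm:rep} cannot be proved by pulling the given torsor back from a locally trivial torsor on a smooth scheme.
\end{ex}

\section{Classifying torsors over Noetherian rings}
\label{sec:classification}
We now combine representability with obstruction theory. After the general statement, we construct the second Chern class and estimate the connectivity of its fiber, first for $\op{G}_2$ and then for the groups of Theorem~\ref{thmintro:exceptional}.

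\subsection{Obstruction theory}
The Nisnevich topos of a Noetherian scheme of Krull dimension $d$ has homotopy dimension $\leq d$ \cite[Theorem 3.18]{CM}. That is, the space of global sections of an $n$-connected sheaf is $(n-d)$-connected.

\begin{thm}
\label{thm:transfer}
Let $k$ and $G$ be as in Theorem~\ref{thm:rep}. Let $\cB_G\to\cY$ be a map of pointed $0$-connected sheaves on $\Sm_k$ with $n$-connected fiber. For a Noetherian $k$-algebra $R$, the map $\HH^1_{\Nis}(R,G)\to\pi_0\,\cY^{\lse}(R)$ is bijective if $\dim R\leq n$ and surjective if $\dim R\leq n+1$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:formal}, $\cY^{\lse}$ is $0$-connected and the fiber of $\cB_G^{\lse}\to\cY^{\lse}$ over the base point is $n$-connected. Any $y\in\cY^{\lse}(R)$ is locally equivalent to the base point, so the fiber over $y$ is an $n$-connected sheaf on $\Spec R$. Its space of sections is non-empty if $\dim R\leq n+1$, and connected if $\dim R\leq n$. Now apply Theorem~\ref{thm:rep}.
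\end{proof}

\subsection{The second Chern class}
For the rest of the paper, $k$ is a perfect field, and $G$ is $\op{G}_2$ or a group from the table in the introduction. We use Morel's theory of strictly $\aone$-invariant sheaves and their contractions $\M_{-1}$ \cite{Morel}. The space $\cB_G$ is $1$-connected with $\bpi_2(\cB_G)=\K^{\op{M}}_2$ \cite[Theorem 1]{MS}.

Write $\EM=\EM(\Z(2),4)$ for the motivic Eilenberg--Mac Lane space. It is also $1$-connected with $\bpi_2=\K^{\op{M}}_2$. Since $\HH^i(P,\Z(2))=0$ for $i>4$ and $P$ smooth, and $\Omega^\infty$ preserves sifted colimits of connective spectra, we have
\[
\pi_0\,\EM^{\lse}(R)=\HH^4(\Spec R,\Z(2)^{\lse}).
\]

Call a strictly $\aone$-invariant sheaf $\M$ \emph{birational} if $\M_{-1}=0$. The sheaves $\bpi_i(\EM)$ are birational for $i\geq3$, because their contractions are the cohomology sheaves of $\Z(1)=\gm[-1]$ in degrees $3-i\leq0$.

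\begin{lem}
\label{lem:birational}
If $\M$ is birational, then $\widetilde\HH^*(\cB_G,\M)=0$ and $\widetilde\HH^*(\EM,\M)=0$.
\end{lem}

\begin{proof}
By the Gersten resolution, the cohomology of $\M$ on a connected smooth variety $U$ is $\M(k(U))$, in degree $0$. For rational $U$ this is $\M(k)$. All terms of the bar construction on $G$ are rational, which gives the first assertion.

The space $\EM$ is weakly $S^{4,2}$-cellular \cite[\S 3]{ABH}: it is built from the spaces $S^{4,2}\wedge U_+$, with $U$ smooth, by colimits and cofiber extensions. These have reduced cohomology $\HH^{*-2}(U,\M_{-2})=0$.
\end{proof}

By the lemma, the Postnikov truncation $\cB_G\to\EM(\K^{\op{M}}_2,2)$ lifts, uniquely up to homotopy, to a pointed map
\[
c_2:\cB_G\longrightarrow\EM.
\]
Its lisse extension defines the second Chern class of a Nisnevich locally trivial torsor over any $k$-algebra.

\subsection{Octonion algebras}
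Octonion algebras over $R$ are equivalent to $\op{G}_2$-torsors, and the Zorn algebras are those induced from $\op{SL}_3$-torsors \cite[\S\S 2.2 and 3.1]{AHW}. Assume here that $k$ is infinite and of characteristic unequal to $2$. We use two results of \cite{AHW}. The fiber of $\cB_{\op{SL}_3}\to\cB_{\op{G}_2}$ is the $2$-connected quadric $\op{Q}_6$ (Proposition 3.1.1). There is an exact sequence
\begin{equation}
\label{eq:pi3}
0\longrightarrow\mathbf{S}\longrightarrow\bpi_3(\cB_{\op{G}_2})\longrightarrow\K_3^{\op{ind}}\longrightarrow0
\end{equation}
in which $\mathbf{S}$ is a quotient of $\K^{\op{M}}_4/3$ and $\K_3^{\op{ind}}$ is birational (Theorem 3.4.6 and Lemma 3.2.1).

Since $k$ is infinite, the sheaf $\K^{\op{M}}_4$ on $\Sm_k$ is the quotient of $\gm^{\otimes4}$ by the Steinberg relations \cite{Kerz}. Its generators and relations are parametrized by smooth affine schemes, so $L_0\K^{\op{M}}_4$ has the same presentation on all $k$-algebras. We denote it by $\K^{\op{M}}_4$ as well.

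\begin{thm}
\label{thm:g2}
Let $X=\Spec R$, where $R$ is a Noetherian $k$-algebra of dimension $\leq3$.
\begin{enumerate}[noitemsep,topsep=1pt]
\item The map $\HH^1_{\Nis}(X,\op{SL}_3)\to\HH^1_{\Nis}(X,\op{G}_2)$ is surjective.
\item The map $c_2:\HH^1_{\Nis}(X,\op{G}_2)\to\HH^4(X,\Z(2)^{\lse})$ is surjective, and its fibers are the orbits of an action of $\HH^3(X,\K^{\op{M}}_4/3)$.
\item If $k$ is algebraically closed and $R$ is reduced and of finite type, then $c_2$ is bijective.
\end{enumerate}
\end{thm}

\begin{proof}
\noindent{\bf Point 1.} Apply Theorem~\ref{thm:transfer} to $\cB_{\op{SL}_3}\to\cB_{\op{G}_2}$, and Theorem~\ref{thm:rep} to $\op{G}_2$.\newline

\noindent{\bf Point 2.} We first identify $\bpi_3(c_2)$. Let $\cX$ be $\cB_{\op{G}_2}$ or $\EM$, and let $\M$ be birational. The relative Hurewicz theorem for $\cX\to\EM(\K^{\op{M}}_2,2)$ and Lemma~\ref{lem:birational} give
\[
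\op{Hom}(\bpi_3(\cX),\M)\cong\HH^4(\EM(\K^{\op{M}}_2,2),\M).
\]
Hence $\bpi_3(c_2)$ is the universal map from $\bpi_3(\cB_{\op{G}_2})$ to a birational sheaf. The surjection in \eqref{eq:pi3} has the same property, since $\op{Hom}(\K^{\op{M}}_4,\M)\subset\M_{-4}=0$. Thus $\bpi_3(c_2)$ is surjective with kernel $\mathbf{S}$, and there is a fiber sequence
\[
\tau_{\leq3}\cB_{\op{G}_2}\longrightarrow\tau_{\leq3}\EM\longrightarrow\EM(\mathbf{S},4).
\]
Take lisse extensions and evaluate on $R$. The truncation maps have $3$-connected fibers, so, as in Theorem~\ref{thm:transfer}, the sets of components of the first two terms are $\HH^1_{\Nis}(X,\op{G}_2)$ and $\HH^4(X,\Z(2)^{\lse})$. By Lemma~\ref{lem:formal} and the bound on $\dim R$, the third term is connected with fundamental group $\HH^3(X,L_0\mathbf{S})$. This group is a quotient of $\HH^3(X,\K^{\op{M}}_4/3)$, since $L_0$ and $\HH^3(X,-)$ are right exact. The assertion follows from the long exact homotopy sequence.\newline

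\noindent{\bf Point 3.} If $F/k$ has transcendence degree $\leq3$, then $K^{\op{M}}_4(F)/3=0$. This follows from the norm residue theorem, or from the Bloch--Kato--Gabber theorem in characteristic $3$. So $\K^{\op{M}}_4/3$ vanishes at the generic points of all \'etale $X$-schemes. It is therefore a filtered union of sheaves supported in dimension $\leq2$, and its $\HH^3$ vanishes.
\end{proof}

\subsection{Spin groups and exceptional groups}
Let $G$ be a group from the table, and put $d=d(G)$. In topology, Bott and Samelson \cite{BS} read off the first homotopy groups of the exceptional groups from the cells of their loop spaces. The input we need is a motivic transcription of their argument, which we include for completeness. It rests on Bachmann's equivalence $\Omega_{\gm}G\simeq\Gr$, where $\Gr$ is the affine Grassmannian \cite[Theorem 15]{Bachmann}.

\subsubsection*{Cells of the affine Grassmannian}
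We recall some standard facts; see \cite{Faltings}. The Schubert cells $\Gr_w\cong\A^{\ell(w)}$ have generating series $\prod(1-q^e)^{-1}$, the product being over the exponents of $G$. The first exponent is $1$. The second is $3$ for spin groups, and $5,4,5,7$ for $\op{F}_4,\op{E}_6,\op{E}_7,\op{E}_8$. So there is exactly one cell of each dimension $\leq d-1$.

The affine Dynkin diagram contains a subdiagram of type $\op{A}_d$ with the affine node at one end. The corresponding Schubert varieties are projective spaces $\PP^1\subset\cdots\subset\PP^d\subset\Gr$, and the ample generator of $\op{Pic}(\Gr)=\Z$ restricts to $\mathscr{O}(1)$ on them.

Finally, $\Gr$ is covered by the translates $U_w$ of its open cell. There are isomorphisms $U_w\cong\Gr_w\times\Gr^w$, under which $0\times\Gr^w$ is the Birkhoff stratum indexed by $w$. This stratum is $\aone$-contractible by means of a $\gm$-action, and all other strata meeting $U_w$ have indices of smaller length.

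\begin{lem}
\label{lem:grassmannian}
The sheaves $\bpi_i(\cB_G)$ are birational for $3\leq i\leq d$.
\end{lem}

\begin{proof}
The vanishing of a strictly $\aone$-invariant sheaf can be tested after base change to $k(t)$, so we may work over an infinite field; all spaces below are pulled back from $k$. By Bachmann's equivalence, $\Gr$ is a connected loop space with $\bpi_j(\Gr)=\bpi_{j+1}(\cB_G)_{-1}$. In particular $\bpi_1(\Gr)=\gm$. We must show that $\bpi_j(\Gr)=0$ for $2\leq j\leq d-1$.\newline

\noindent{\bf Step 1.} We claim that $\HH^j(\Gr,\M)\to\HH^j(\PP^j,\M)$ is injective for $j\leq d-1$ and every strictly $\aone$-invariant $\M$. Let $W_i$ be the union of the $U_w$ with $\ell(w)\leq i$. By Zariski excision,
\[
W_i/W_{i-1}\simeq\bigvee_{\ell(w)=i}\Gr_w/(\Gr_w\smallsetminus0)\simeq\bigvee_{\ell(w)=i}S^{2i,i}.
\]
The reduced cohomology of $S^{2i,i}$ is concentrated in degree $i$, so $\HH^j(\Gr,\M)\to\HH^j(W_j,\M)$ is injective. For $i\leq j$ there is a single $w$ of length $i$, and $\PP^j\cap W_i$ is the union of the first $i+1$ standard charts of $\PP^j$. The cell $\Gr_w\subset\PP^j$ is a transversal slice to the complement of $\PP^j\cap W_{i-1}$ in $\PP^j\cap W_i$. Therefore $\PP^j\to W_j$ induces equivalences on the successive quotients of the two filtrations, and hence an isomorphism on cohomology.\newline

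\noindent{\bf Step 2.} The truncation $\Gr\to\B\gm\simeq\PP^\infty$ classifies a generator of $\op{Pic}(\Gr)$, and we may assume that it restricts to the standard inclusion on $\PP^d$. Suppose inductively that $\bpi_i(\Gr)=0$ for $2\leq i<j$, where $j\leq d-1$, and put $\M=\bpi_j(\Gr)$. As $\Gr$ is a loop space, $\tau_{\leq j}\Gr$ is the fiber of a class $\kappa\in\HH^{j+1}(\PP^\infty,\M)$. This class vanishes on $\Gr$, hence on $\PP^{j+1}$. Since $\HH^{j+1}(\PP^\infty,\PP^{j+1};\M)=0$, we get $\kappa=0$.

Consequently there is a class $\iota\in\HH^j(\Gr,\M)$ inducing the identity on $\bpi_j$. By the same vanishing, its restriction to $\PP^{j+1}$ extends to $\PP^\infty$. Subtracting the pullback of this extension does not change the effect of $\iota$ on $\bpi_j$, and makes $\iota$ vanish on $\PP^j$. By Step 1 we then have $\iota=0$, so $\M=0$.
\end{proof}

\subsubsection*{The classification}
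\begin{thm}
\label{thm:exceptional}
Let $k$ be a perfect field, and let $X=\Spec R$ for a Noetherian $k$-algebra $R$. The map $c_2:\HH^1_{\Nis}(X,G)\to\HH^4(X,\Z(2)^{\lse})$ is bijective if $\dim R\leq d(G)$ and surjective if $\dim R\leq d(G)+1$.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:transfer}, it suffices to show that the fiber $\cF$ of $c_2:\cB_G\to\EM$ is $d$-connected. It is $1$-connected because $c_2$ is an isomorphism on $\bpi_2$. Contraction is exact, so Lemma~\ref{lem:grassmannian} and the long exact sequence show that $\bpi_i(\cF)$ is birational for $2\leq i\leq d$.

Suppose that $\cF$ is $(i-1)$-connected with $2\leq i\leq d$, and put $\M=\bpi_i(\cF)$. The first stage of the Moore--Postnikov factorization of $c_2$ is classified by an element of $\widetilde\HH^{i+1}(\EM,\M)$, which is zero by Lemma~\ref{lem:birational}. That stage is thus $\EM\times\EM(\M,i)$. We obtain a class in $\widetilde\HH^i(\cB_G,\M)$ whose restriction to $\cF$ induces the identity of $\M$. This class is zero, again by Lemma~\ref{lem:birational}. Hence $\M=0$, and the result follows by induction on $i$.
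\end{proof}

\begin{footnotesize}

\end{footnotesize}
\end{document}
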